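\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\bG}{\overline G}
\newcommand{\tG}{\widetilde G}
\newcommand{\tD}{\widetilde D}
\newcommand{\tm}{\widetilde{\mathfrak m}}
\newcommand{\tn}{\widetilde\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dom}{dom}
\numberwithin{equation}{section}

\title{Dirac operators for spaces with Ricci curvature bounded below}
\author{Claude}
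\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Debord and Lescure extended the Dirac element of a manifold to stratified
pseudomanifolds. We treat singular spaces which have neither tubes nor depth:
the non-collapsed $\mathrm{RCD}(K,n)$ spaces without boundary. They include
Alexandrov spaces and non-collapsed Ricci limits. We define spin structures
and a Dirac operator on them. The main result is that, on a compact spin
space, this operator is essentially self-adjoint, has compact resolvent and
satisfies the Lichnerowicz inequality. Its $KO$-homology class gives
Poincar\'e duality on the regular part and is stable under Gromov--Hausdorff
convergence. No approximation by smooth manifolds is assumed.
\end{abstract}

\maketitle

\section*{Introduction}

Index theory on a closed spin manifold starts from the fact that the Dirac
operator is self-adjoint and defines a fundamental class in $K$-homology
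\cite{Ka}. Its applications to geometry come from the Lichnerowicz formula.
One would like to keep both facts on singular spaces.

In \cite{DL}, C.~Debord and J.-M.~Lescure obtained a Dirac element and a
$K$-duality for every compact stratified pseudomanifold, as a basis for index
theory on these spaces. The geometric Dirac operator of a conical metric on
such a space was studied by A.~Chou \cite{Chou}, following J.~Cheeger
\cite{Ch}, and in any depth by P.~Albin and J.~Gell-Redman \cite{AG}. These
works rely on conical neighborhoods of the strata and on induction on the
depth.

The singular spaces which arise from lower curvature bounds have no such
structure. The natural class is that of non-collapsed $\mathrm{RCD}(K,n)$
spaces \cite{DG2}. It contains the Alexandrov spaces \cite{Pe}, the
non-collapsed limits of manifolds with $\Ric\geq K$ \cite{CC}, and the
stratified spaces with $\Ric\geq K$ and angles at most $2\pi$ \cite{BKMR}. Its
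members are stratified only by the symmetries of their tangent cones. The
strata may be dense or be Cantor sets, and tangent cones need not be unique.
M.~Gromov \cite{Gr} lists Alexandrov spaces among the singular spaces where
minimal hypersurfaces are available and Dirac operators are not. The closest
earlier work we know is that of J.~Lott \cite{Lo2}, who gives sufficient
conditions for a singular space to carry a scalar curvature measure and a
Dirac operator.

Here we construct the Dirac operator $D$ on every compact spin space of this
class without boundary. We prove that it is self-adjoint with compact
resolvent and that
\[
 \|D\psi\|^2\ \geq\ \|\nabla\psi\|^2+\frac{nK}{4}\|\psi\|^2
\]
on its whole domain (Theorem \ref{main}). The class $[D]\in KO_n(X)$ is stable
under non-collapsed convergence (Theorem \ref{stable}) and restricts to an
orientation of the regular part (Theorem \ref{dual}). The Lichnerowicz--Hitchin
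vanishing theorem and the sharp eigenvalue bound of Friedrich follow.

The difficulty is self-adjointness. On a flat two-dimensional cone of angle
$2\pi\beta$ it holds exactly when $\beta\leq1$. Euclidean space is thus a
borderline case, so closeness to it cannot suffice, and edges with arbitrarily
small defect may be dense. On the regular part we replace the metric by its
average wherever harmonic coordinates begin to degenerate. The Bochner
inequality, tested against a convex function of the metric, shows that this
truncation creates enough positive scalar curvature to control the error. On
the rest of the space, a choice of points with extremal density takes the
place of the induction on the depth.

We do not give a cohomological formula for the contribution of the singular
set to the index, and we do not treat boundaries or collapsed spaces.

Related work concerns Dirac operators under collapse with bounded curvature
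\cite{Lo1}, orientability of RCD spaces \cite{BBP}, and Hodge Laplacians on
RCD and Alexandrov spaces \cite{Gi,HA}. The bi-Lipschitz charts of \cite{OA}
are not used, since we need the Bochner inequality for the coordinates.

\section{Basic definitions}

\subsection{Around RCD spaces}

We fix $n\geq2$. A \emph{space} is a complete $\mathrm{RCD}(K,n)$ space
$(X,d,\m)$ with $\m=\mathcal H^n$ and without boundary, that is, no tangent
cone is a half-space. We recall the results that we use.

\subsubsection{Geometry}\label{geom}
The density $\Theta(x)=\lim_{r\to0}\m(B_r(x))/\omega_nr^n$ lies in $]0,1]$, is
lower semicontinuous, and equals $1$ almost everywhere. Where it equals $1$,
the tangent cone is $\RR^n$. The Bishop--Gromov inequality holds. Pointed
spaces with a given $K$ and with $\m(B_1(x))$ bounded below form a compact
class for measured Gromov--Hausdorff convergence \cite{DG2,BNS}.

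If $Y$ is a space with $K=0$ and $\m(B_r(y))/r^n$ does not depend on $r$, then
$Y$ is a metric cone with vertex $y$ \cite{DG1}. By the splitting theorem,
$Y=\RR^k\times\cC$, where $\cC$ is a cone with a single vertex $o$. The
vertices of $Y$ are its points of minimal density and form the \emph{spine}
$\RR^k\times\{o\}$. We write $t$ for the coordinate in $\RR^k$ and $\rho$ for
the distance to the spine. Unless $Y=\RR^n$, the cone $\cC$ is a space of
dimension $\ell=n-k\geq2$. If $\ell=2$, it is the flat cone $\cC_\beta$ of
angle $2\pi\beta$, with $\beta=\Theta(y)$.

\subsubsection{Calculus}\label{calc}
Spaces are locally doubling and satisfy a local $(1,1)$-Poincar\'e inequality
\cite{Ra}. This gives a local Sobolev embedding $W^{1,2}\subset L^p$ with
$p>2$, and the inequality
\begin{equation}\label{haj}
 |f(y)-f(z)|\leq C\,d(y,z)\big(\mathcal M|\nabla f|(y)+\mathcal M|\nabla f|(z)\big),
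\end{equation}
where $\mathcal M$ is a local maximal function \cite{HK}. For $|K|s\leq1$, the
heat semigroup $P_s$ has Gaussian upper bounds and satisfies
$|\nabla P_sf|^2\leq Cs^{-1}P_s(f^2)$ \cite{JLZ}. Along a convergent sequence
of spaces, the Dirichlet energy is lower semicontinuous. Bounded sequences of
harmonic functions subconverge locally uniformly to harmonic functions, and
their gradients converge strongly in $L^2_{loc}$ \cite{AH}.

Let $u:U\to\RR^n$ be harmonic. It is locally Lipschitz, its Gram matrix
$G^{ab}=\ip{\nabla u^a}{\nabla u^b}$ is in $W^{1,2}_{loc}$, and the Hessians
$H^a=\Hess u^a$ are in $L^2_{loc}$. They satisfy the Leibniz rule and the
Koszul formula \cite{Gi}:
\begin{equation}\label{koszul}
 2H^c(\nabla u^a,\nabla u^b)=\ip{\nabla u^a}{\nabla G^{bc}}
 +\ip{\nabla u^b}{\nabla G^{ac}}-\ip{\nabla u^c}{\nabla G^{ab}} .
\end{equation}
For a bounded symmetric matrix $w$ of class $W^{1,2}$, compactly supported in
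$U$, we set
\[
 \Ric(w)=-\int\Big(\tfrac12\ip{\nabla G^{ab}}{\nabla w_{ab}}
 +w_{ab}\ip{H^a}{H^b}+Kw_{ab}G^{ab}\Big)\,d\m .
\]
The Bochner inequality of \cite{Gi}, applied to the linear combinations of the
$u^a$, says that $\Ric$ is given on Lipschitz matrices by a positive
semidefinite matrix of measures. Approximating $w$ by the heat flow, we get
\begin{equation}\label{bochner}
 w\geq0\quad\Longrightarrow\quad\Ric(w)\geq0 .
\end{equation}

\subsubsection{Harmonic charts}\label{charts}
Let $\eps>0$. A \emph{chart} is a harmonic homeomorphism $u$ from an open set
$U$ onto an open subset of $\RR^n$ with the following property. For every ball
$B=B_r(y)$ with $r$ small, locally uniformly in $y\in U$, the mean $G_B$ of
$G$ over $B$ is invertible. Moreover the \emph{normalized coordinates}
$v=G_B^{-1/2}(u-u(y))$ and their Gram matrix $G_v$ satisfy, on $20B$,
\begin{equation}\label{chart}
 \big||v(z)-v(z')|-d(z,z')\big|\leq\eps r,\qquad G_v\leq1+\eps,\qquad
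 \fint_{20B}|G_v-1|\,d\m\leq\eps .
\end{equation}
Since $v$ is open, $v(B_s(y))$ contains the Euclidean ball of radius
$s-\eps r$ for $s\leq19r$.

For every $\eps$ there are $\eps_0,c>0$ such that the following holds. If
$|K|s^2\leq\eps_0$ and $\m(B_s(x))\geq(1-\eps_0)\omega_ns^n$, then $B_{cs}(x)$
carries a chart for which $G$ has mean $1$, and \eqref{chart} holds whenever
$20B\subset B_{cs}(x)$. This is the transformation theorem of Cheeger, Jiang
and Naber \cite{CJN} together with the sharp gradient bound for splitting
maps. For RCD spaces see \cite[\S3]{BNS} and \cite{HP}. Openness follows from
the Reifenberg theorem \cite{CC,KM} and invariance of domain.

We fix $\eps=\eps(n)$ small enough for Lemma \ref{calculus} and Paragraph
\ref{trunc}. We then fix $\eps_0$ so small that the statement above holds in
all dimensions $\leq n$, and that the products of the resulting charts with
Euclidean coordinates are again charts. The open set
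\[
 X^\circ=\{\Theta>1-\eps_0\}
\]
is called the \emph{regular part}. It has full measure and is covered by
charts. It may contain a dense set of singular points, and $G$ need not be
locally bounded below.

\subsection{Generalities about self-adjointness}

Let $D$ be a closed symmetric operator on the $L^2$ sections of a measurable
Hermitian bundle over a space. Assume that its domain $\cD$ is stable under
bounded Lipschitz functions $f$, and that $[D,f]$ is a bundle map $c(df)$ of
norm $|\nabla f|$. The same then holds for $D^*$. For an open set $W$, let
$\cD_{loc}(W)$ consist of the $\psi\in L^2(W)$ such that $f\psi\in\cD$ for
every Lipschitz $f$ compactly supported in $W$.

\begin{definition}
A point is \emph{good} if it has a neighborhood $W$ such that every element of
$\dom D^*$ with compact support in $W$ lies in $\cD$. The other points are
\emph{bad}.
\end{definition}

The bad points form a closed set. By a partition of unity, an element of
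$\dom D^*$ whose support is a compact set of good points lies in $\cD$.

\begin{lemma}\label{criterion}
Suppose that for every real $\mu\neq0$ and every $\xi\in L^2(W)$ there is
$\psi\in\cD_{loc}(W)$ with $(D+i\mu)\psi=\xi$ and $\|\psi\|\leq\|\xi\|/|\mu|$.
Then all points of $W$ are good.
\end{lemma}

\begin{proof}
Let $\eta\in\dom D^*$ have compact support in $W$. Solving
$(D-i\mu)\psi=\eta$ and pairing with $\eta$ gives
\begin{equation}\label{apriori}
 |\mu|\,\|\eta\|\leq\|(D^*+i\mu)\eta\| .
\end{equation}
Now solve $(D+i\mu)\psi=(D^*+i\mu)\eta$ and let $\mu\to+\infty$. The
difference $\omega=\psi-\eta$ stays bounded in $L^2$, and
$(D^*+i\mu)(f\omega)=c(df)\omega$ for every cutoff $f$ in $W$. Take cutoffs
with $f_2=1$ on the support of $\eta$ and $f_1=1$ on the support of $f_2$.
Applying \eqref{apriori} twice gives $\|f_1\omega\|=O(\mu^{-1})$ and
$\|f_2\omega\|=O(\mu^{-2})$. Hence $\|D^*(f_2\omega)\|=O(\mu^{-1})$, and
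$f_2\psi\in\cD$ converges to $\eta$ in graph norm.
\end{proof}

\section{Spin spaces}

\subsection{Definitions}

We identify the domain $U$ of a chart with its image and write $dx$ for
Lebesgue measure. A function is \emph{tame} if it is bounded, has compact
support in $U$, and vanishes almost everywhere outside $\{G\geq c\}$ for some
$c>0$.

\begin{lemma}\label{calculus}
In a chart the following hold.
\begin{enumerate}
\item $G$ is invertible almost everywhere and $\m=(\det G)^{-1/2}dx$.
\item A tame function $f$ is in $W^{1,2}(X)$ if and only if it is in
$W^{1,2}(\RR^n)$. In that case $\nabla f=\partial_af\,\nabla u^a$.
\item Harmonic functions are of class $C^{1,1/3}$. The interior bounds are
uniform for the charts provided by \ref{charts}.
\end{enumerate}
\end{lemma}

\begin{proof}
1) By \eqref{chart}, the set $\{\det G=0\}$ has no density point. At almost
every $y$, the blow-ups of $u$ are linear maps on $\RR^n$ with Gram matrix
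$G(y)$. As $u$ is open, the ratio of $dx$ to $\m$ on $B_r(y)$ tends to
$\det G(y)^{1/2}$. Locally $dx\leq C\m$, so differentiation of measures gives
the formula.

2) Let $y$ be a Lebesgue point of $G$ with $G(y)\geq c$. By \eqref{chart},
$G_B\geq c/2$ for the small balls $B$ centered at $y$. Hence
$d(y,z)\leq Cc^{-1/2}|u(y)-u(z)|$ for $z$ near $y$. For tame
$f\in W^{1,2}(X)$, \eqref{haj} therefore holds locally with the Euclidean
distance, and $f\in W^{1,2}(\RR^n)$ by \cite{Ha}. Outside sets of small
measure, $f$ agrees with $C^1$ functions of $u$. Locality of the gradient
gives the formula for $\nabla f$.

Conversely, let $f\in W^{1,2}(\RR^n)$ be tame, with mollifications $f_j$. Let
$\zeta$ be a Lipschitz function equal to $1$ on $\{G\geq c\}$ and to $0$
outside $\{G\geq c/2\}$. Then $\zeta(G)f_j$ is bounded in $W^{1,2}(X)$ and
converges to $f$.

3) For $h$ harmonic, let $e(r)$ be the uniform distance on $B_r(y)$ from $h$
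to the affine functions of $u$. There is $\theta=\theta(n)<1$ such that
$e(\theta r)\leq\theta^{3/2}e(r)$ when $\eps$ and $|K|r^2$ are small.
Otherwise \eqref{chart} and \ref{calc} would give, in the limit, a bounded
harmonic function on the Euclidean ball which violates Taylor's formula. Thus
$e(r)\leq Cr^{3/2}$. Next, $G_{B_{r/2}(y)}\geq(1-C\eps)G_{B_r(y)}$, so
$G_{B_r(y)}\geq cr^{1/4}$, and $B_r(y)$ contains a Euclidean ball of radius
$cr^{9/8}$ centered at $y$. On Euclidean balls of radius $s$, the function $h$
is thus within $Cs^{4/3}$ of an affine function. This is Campanato's criterion
for $C^{1,1/3}$.
\end{proof}

So $X^\circ$ is a $C^1$ manifold, with a measurable Riemannian metric given by
$G^{-1}$ in each chart. On $\{G\geq c\}$, the matrix $G$ agrees locally with a
uniformly elliptic matrix of class $W^{1,2}(\RR^n)$. Its Christoffel symbols
$\Gamma^c_{ab}$ are therefore defined almost everywhere. Formula
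\eqref{koszul} and the harmonicity of $u$ read
\begin{equation}\label{gauge}
 H^c=-\Gamma^c_{ab}\,dx^adx^b,\qquad G^{ab}\Gamma^c_{ab}=0 .
\end{equation}
Let $u'$ be another chart and $J=\partial u'/\partial u$. Then
$JG=(\ip{\nabla u'^a}{\nabla u^b})$ is of class $W^{1,2}$, and the Leibniz
rule gives the usual transformation law for the Christoffel symbols.

Assume that $X^\circ$ has a spin structure. It provides compatible lifts of
the Jacobians $J$ to the double cover of $GL^+_n(\RR)$. Positive definite
matrices lift canonically. We thus get lifts to $\mathrm{Spin}(n)$ of the
rotations $G'^{-1/2}JG^{1/2}$, which relate the orthonormal frames
$G^{1/2}\partial$. These lifts are locally smooth functions of $(J,G)$.

A \emph{spinor} is a family of measurable functions, one in each chart, with
values in the Clifford algebra $\mathrm{Cl}_n$ and related by these lifts. We
complexify when resolvents are used. A \emph{test spinor} is a finite sum of
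spinors supported in charts, with tame components of class $W^{1,2}$. By Lemma
\ref{calculus} this notion does not depend on the charts. Test spinors are
dense in $L^2$ and are stable under Lipschitz functions.

\subsection{The blow-up process}\label{blowup}

Let pointed spaces $X_i$ converge to a space $Y$, and let each $X_i^\circ$
have a spin structure. By \ref{calc} and \ref{charts}, after passing to a
subsequence, $Y^\circ$ has a countable atlas made of limits of charts of
$X_i$. By Lemma \ref{calculus}(3), the transition maps converge in
$C^1_{loc}$. After passing to a further subsequence, the lifted Jacobians
converge too, and they define a spin structure on $Y^\circ$. The same argument
applied to the union of two atlases shows that it does not depend on the
atlas. From now on, convergence includes that of the spin structures.

In each chart of this atlas, strong convergence of the gradients gives
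\[
 \int\Phi(x,G_i)\,d\m_i\longrightarrow\int\Phi(x,G)\,d\m
\]
for continuous $\Phi$ with compact support in $x$. It follows that $G_i\to G$
in $L^1_{loc}(dx)$. It also follows that, on compact sets, the upper limit of
$\m_i(\{G_i\not\geq c\})$ tends to $0$ with $c$.

Spinors $\psi_i$ with bounded $L^2$ norms converge \emph{weakly} to $\psi$ if
$(\det G_i)^{-1/4}\psi_i$ converges to $(\det G)^{-1/4}\psi$ weakly in
$L^2_{loc}(dx)$ in each of these charts. They converge \emph{strongly} if
moreover $\|\psi_i\|\to\|\psi\|$. The usual rules hold. Bounded sequences
subconverge weakly, every $L^2$ spinor on $Y$ is a strong limit, and the
scalar product of a weakly and a strongly convergent sequence converges.

A \emph{blow-up} of a compact space $X$ is a limit of $(X,r_i^{-1}d,x_i)$ with
$r_i\to0$ and arbitrary base points $x_i$. By a diagonal argument, limits of
rescaled blow-ups are blow-ups.

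For $\beta\leq1-\eps_0$, the regular part of $\RR^{n-2}\times\cC_\beta$ is the
complement of the spine. It has two spin structures, and one of them extends
across the spine.

\begin{definition}\label{spin}
A \emph{spin space} is a compact space $X$ with a spin structure on $X^\circ$
such that, on every blow-up of the form $\RR^{n-2}\times\cC_\beta$ with
$\beta\leq1-\eps_0$, the limit spin structure extends across the spine.
\end{definition}

Some condition in codimension two is necessary. With the other spin structure,
the Dirac operator of $\cC_\beta$ is not essentially self-adjoint \cite{Chou}.

\subsection{Examples}\label{examples}

(1) Closed Riemannian spin manifolds are spin spaces. By Theorem \ref{stable}
below, so are their non-collapsed compact limits under a lower Ricci bound.

(2) Suppose that $X$ is compact and that $X^\circ$ lies in an open topological
manifold $X_0\subset X$ with $w_1=w_2=0$ and
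$\mathcal H^{n-2}(X\setminus X_0)=0$. Then any spin structure on $X_0$ makes
$X$ a spin space.

Indeed, let rescalings $X_i$ converge to $\RR^{n-2}\times\cC_\beta$. On a
large closed ball, approximate $(t,\rho)$ by Lipschitz maps $(t_i,\rho_i)$
with $\rho_i\geq0$. The image of the complement of $X_0$ under $t_i$ is closed
and negligible, so it misses a small open disc $\Delta_i$ near $0$. Over
$\Delta_i\times\,]-1,2[$, the map $(t_i,\rho_i)$ is a proper map defined on a
spin manifold. By topological transversality \cite{FQ}, its fiber has a well
defined class in $\Omega_1^{\mathrm{Spin}}=\ZZ/2$. This class is zero, since
the fibers over negative values are empty. On the other hand, the converging
atlases patch into spin embeddings in $X_i$ of a neighborhood of the circle
$\{t=0,\ \rho=1\}$. The class is therefore that of this circle, which bounds.

(3) In a compact Alexandrov space without boundary, the non-manifold points
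have Hausdorff codimension at least $3$ \cite{BGP,Kap}. It is thus a spin
space as soon as its manifold part is spin. The same holds for the stratified
spaces of \cite{BKMR}.

\section{The Dirac operator of a spin space}

In this section $X$ is any space with a spin structure on $X^\circ$. It need
not be compact.

\subsection{The construction}

Consider first a bounded uniformly elliptic matrix $G$ of class $W^{1,2}$ on
an open subset of $\RR^n$, and the metric $G^{-1}$. Set
\[
 V^c=G^{ab}\Gamma^c_{ab}-G^{cb}\Gamma^a_{ab},\qquad
 F=G^{ab}\big(\Gamma^c_{ad}\Gamma^d_{bc}-\Gamma^c_{ab}\Gamma^d_{cd}\big).
\]
For smooth $G$ the scalar curvature is $\operatorname{div}V+F$. As in
\cite{LL}, we use the integrated form of the Lichnerowicz formula:
\begin{equation}\label{lich}
 \|D\psi\|^2-\|\nabla\psi\|^2=\frac14\int\big(-V(|\psi|^2)+F|\psi|^2\big)\,
 d\mathrm{vol}.
\end{equation}
Only first derivatives occur. By mollifying $G$ and $\psi$, we see that
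\eqref{lich} and the symmetry of $D$ hold for all bounded compactly supported
spinors of class $W^{1,2}$.

On $X$, the classical formulas in the frame $G^{1/2}\partial$ define
$\nabla\psi$ and $D\psi$ in $L^2$ for every test spinor $\psi$, independently
of the chart. The operator $D$ is symmetric.

\begin{definition}
The \emph{Dirac operator} of $X$ is the closure of this operator. We still
denote it by $D$, and we denote its domain by $\cD$.
\end{definition}

\begin{proposition}\label{lichprop}
For every $\psi\in\cD$ we have $\nabla\psi\in L^2$ and
\[
 \|D\psi\|^2\geq\|\nabla\psi\|^2+\frac{nK}4\|\psi\|^2 .
\]
Moreover $|\psi|\in W^{1,2}(X)$ and $|\nabla|\psi||\leq|\nabla\psi|$.
\end{proposition}

\begin{proof}
In a chart, \eqref{gauge} gives $V=\frac12\nabla\log\det G$. At a point where
$G=1$ it also gives
\[
 F=\sum H^a_{bc}H^b_{ac}=\tfrac12\sum|\nabla G^{ab}|^2-\sum|H^a|^2 ,
\]
because $\partial_cG^{ab}=H^a_{bc}+H^b_{ac}$. These expressions are covariant
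under linear changes of coordinates. Hence, for tame $f\in W^{1,2}$,
\begin{equation}\label{scal}
 \Ric(fG^{-1})=\int\big(-\ip V{\nabla f}+(F-nK)f\big)\,d\m .
\end{equation}
With \eqref{bochner} and \eqref{lich}, this proves the inequality for test
spinors supported in a chart. If $\sum f_j^2=1$, the value of
$\|D\psi\|^2-\|\nabla\psi\|^2$ is the sum of its values on the $f_j\psi$. So
the inequality holds for all test spinors. The last assertion holds for them
because the connection is metric. Everything extends to $\cD$ by continuity.
\end{proof}

\begin{lemma}\label{compact}
Let $X_i\to Y$ as in \ref{blowup}. Let $\psi_i\in\cD(X_i)$ be bounded in graph
norm and converge weakly to $\psi$. Then $\psi\in\dom D^*$, the spinors
$D\psi_i$ converge weakly to $D^*\psi$, and $|\psi|\in W^{1,2}(Y)$. If the
supports stay at bounded distance from the base points, then $\psi_i$
converges strongly.
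\end{lemma}

\begin{proof}
In a converging chart, \eqref{bochner} with $w=f^2\cdot1$ bounds the Hessians,
and hence $\nabla G_i$, in $L^2_{loc}$. Take $\zeta$ as in the proof of Lemma
\ref{calculus}. Let $\xi$ be a test spinor on $Y$, supported in this chart and
in $\{G\geq c\}$. Then $\xi_i=\zeta(G_i)\xi$ is a test spinor on $X_i$ and
converges strongly to $\xi$. The spinors $D\xi_i$ converge weakly to $D\xi$,
since they are affine in $\partial G_i$ with bounded coefficients that converge
in measure. Passing to the limit in
$\ip{D\psi_i}{\xi_i}=\ip{\psi_i}{D\xi_i}$ proves the first two assertions.

We have $|\partial(\zeta(G_i)\psi_i)|\leq C(|\nabla\psi_i|+|\nabla G_i||\psi_i|)$,
with $C$ depending on $c$. So $\zeta(G_i)\psi_i$ is bounded in
$W^{1,1}_{loc}(dx)$, and $\psi_i\to\psi$ in measure in each chart. By
Proposition \ref{lichprop}, $|\psi_i|$ is bounded in $L^p$ on bounded sets for
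some $p>2$. Sets of small measure therefore carry uniformly small $L^2$ norm.
In a bounded region, this applies to the complement of a large finite union of
charts and to the sets $\{G_i\not\geq c\}$. Strong convergence on bounded sets
follows. Lower semicontinuity of the energy gives $|\psi|\in W^{1,2}(Y)$.
\end{proof}

\subsection{The truncated metrics}\label{trunc}

Fix a chart and open sets $W\Subset W'\Subset U$. In this paragraph $C$
depends only on $n$. We choose $A$ large, then $\delta$ small, then $\eps$
small, all in terms of $n$, and we put $M=8\sqrt n$. The scale $r$ is small in
terms of $K$, the chart, $W$ and $W'$.

\subsubsection{The reference metric}
Take a maximal $r$-separated set $\{y_j\}$ in a compact neighborhood of
$\overline{W'}$. Let $v_j$ be the normalized coordinates of $B_j=B_r(y_j)$.
Let $\varphi_j=\varphi(|v_j|/r)$, where $\varphi\geq0$ is smooth, equals $1$
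on $[0,2]$ and vanishes on $[3,\infty[$. By \eqref{chart}, the matrices
$G_{B_j}$ of overlapping supports differ by a factor $1+O(\eps)$. We set
\[
 \bG=(1+C\eps)\,\frac{\sum\varphi_jG_{B_j}}{\sum\varphi_j}.
\]
The \emph{cells} $\{|v_j|<2r\}$ which meet $W'$ cover it with bounded overlap.
On each of them, in the coordinates $v_j$,
\begin{equation}\label{ref}
 G\leq\bG,\qquad|\bG-1|+r|\partial\bG|+r^2|\partial^2\bG|\leq C\eps,\qquad
 \fint|G-\bG|\,d\m\leq C\eps .
\end{equation}
Let $\sigma$ be the Hilbert--Schmidt norm of $1-\bG^{-1/2}G\,\bG^{-1/2}$. It
is invariant under linear changes of coordinates. Take a smooth function
$\zeta_0$ with values in $[0,1]$, equal to $1$ on $[0,3]$ and to $0$ on
$[4,\infty[$, and set
\[
 \tG=\bG+\zeta_0(\sigma/\delta)(G-\bG).
\]
This matrix is uniformly elliptic and of class $W^{1,2}$. It equals $G$ where
$\sigma\leq3\delta$. We mark the objects of the metric $\tG^{-1}$ with a
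tilde. Since $G\leq\tG$, we have $\tm\leq\m$. In a cell,
\begin{equation}\label{tildeG}
 |\tG-1|\leq C\delta,\qquad
 |\partial\tG|\leq C\big(|\nabla G|\,1_{\sigma\leq4\delta}+\eps/r\big).
\end{equation}
Here $|\nabla G|^2=\bG_{ac}\bG_{bd}\ip{\nabla G^{ab}}{\nabla G^{cd}}$, where
lower indices denote the inverse matrix. On $\{\sigma\leq6M\delta\}$ the three
metrics and their measures are comparable, and $|H^a|\leq C|\nabla G|$ in each
cell by \eqref{koszul}.

\subsubsection{The main estimate}
Let $\vartheta$ be the piecewise affine function of $\sigma$ which is $0$ for
$\sigma\leq2\delta$ and $1$ for $\sigma\geq3\delta$. The following bound is
uniform in $r$.

\begin{proposition}\label{key}
For every smooth spinor $\psi$ compactly supported in $W$, with norms taken
for $\tG$,
\[
 \big\||d\vartheta|\,\psi\big\|^2\leq
 C\delta^{-2}\big(\|\tD\psi\|^2+|K|\,\|\psi\|^2\big).
\]
\end{proposition}

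\begin{proof}
1) \emph{A function which is subharmonic up to Ricci curvature.}
The function $\sigma^2$ is smooth in $(x,G)$. Its derivative in $G$ is $-2Q$,
where
\[
 Q=\bG^{-1}(\bG-G)\bG^{-1},\qquad0\leq Q\leq\sigma G^{-1}.
\]
Let $\phi\geq0$ be bounded, of class $W^{1,2}$, compactly supported in $W$,
and zero outside $\{\delta/2<\sigma\leq6M\delta\}$. The chain rule, the
harmonicity of $u$ and \eqref{ref} give
\begin{multline*}
 4\Ric(\phi Q)-\int\ip{\nabla\sigma^2}{\nabla\phi}\,d\m\\
 =\int\phi\Big(2|\nabla G|^2-4Q_{ab}\ip{H^a}{H^b}
 +O\big(\eps r^{-1}|\nabla G|+\eps r^{-2}+|K|\big)\Big)d\m .
\end{multline*}
For small $\delta$, the bracket is at least
$|\nabla G|^2-C\eps r^{-2}-C|K|$.

We remove the negative terms with a small potential. Let
$S=W'\cap\{\sigma>\delta/2\}$ and
\[
 b=-r^{-2}\int_0^{r^2}P_s1_S\,ds,\qquad\text{so that}\qquad
 \Delta b=r^{-2}(1_S-P_{r^2}1_S).
\]
By \eqref{ref}, $S$ has measure at most $C\eps\delta^{-1}r^n$ in each ball of
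radius $r$. The Gaussian bound gives
$P_s1_S\leq\min\big(1,C\eps\delta^{-1}(r^2/s)^{n/2}\big)$ for $s\leq r^2$.
With the gradient bound of \ref{calc}, we get for small $\eps$
\[
 |b|\leq\delta^2/2,\qquad r|\nabla b|\leq\delta,\qquad
 \Delta b\geq r^{-2}/2\ \text{ on }S .
\]
Thus $q=\sigma^2+b$ satisfies
\begin{equation}\label{sub}
 4\Ric(\phi Q)\geq\int\Big(\ip{\nabla q}{\nabla\phi}
 +\phi\big(|\nabla G|^2+r^{-2}/4\big)\Big)d\m .
\end{equation}

2) \emph{A lower bound for the scalar curvature.}
Let $\chi_0$ be smooth and nondecreasing, equal to $0$ up to $\delta^2$ and to
$1$ from $3\delta^2$ on. Then $\chi=\chi_0(q)$ vanishes where
$\sigma\leq\delta/2$ and equals $1$ where $\sigma\geq2\delta$. Assume
$24AM\delta\leq1$. On $\{\sigma\leq6M\delta\}$ we set
\[
 \Psi=\log\det(\bG^{-1}G)+A\int_0^q\chi_0,\qquad\text{so that}\qquad
 -2\sqrt n\,\sigma\leq\Psi\leq-\sigma/2 .
\]
Let $\lambda_0$ be smooth, with $0\leq\lambda_0'\leq C/\delta$, equal to $0$
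up to $-2M\delta$ and to $1$ from $-M\delta$ on. Put $\lambda=\lambda_0(\Psi)$
where $\sigma\leq6M\delta$, and $\lambda=0$ elsewhere. Then $\lambda=1$ for
$\sigma\leq4\delta$ and $\lambda=0$ for $\sigma\geq4M\delta$. In particular
$\lambda$ is a Lipschitz function of $(x,G,b)$. Put
\[
 f=|\psi|^2,\qquad E^2=\lambda\chi\big(|\nabla G|^2+r^{-2}/4\big),\qquad
 V'=V+\tfrac A2\chi\nabla q .
\]
Where $\lambda\neq0$ we have $G^{-1}\geq2A\chi Q$. We use \eqref{bochner}, and
then \eqref{sub} with $\phi=\lambda\chi f$. Dropping the nonnegative term in
$\chi_0'$, we get
\[
 \Ric(\lambda fG^{-1})\geq2A\Ric(\lambda\chi fQ)
 \geq\frac A2\int\big(\chi\ip{\nabla q}{\nabla(\lambda f)}+E^2f\big)\,d\m .
\]
By \eqref{scal} this reads
\[
 \int\big(-\ip{V'}{\nabla(\lambda f)}+(F-nK)\lambda f\big)\,d\m
 \geq\frac A2\int E^2f\,d\m .
\]
Now $2V'=\nabla\Psi+\nabla\log\det\bG$. Hence
\[
 -\ip{V'}{\nabla\lambda}\leq\tfrac18\lambda_0'(\Psi)\,|\nabla\log\det\bG|^2
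 \leq C\eps^2\delta^{-1}r^{-2}\,1_{3\delta<\sigma\leq6M\delta}.
\]
Setting $I=r^{-2}\int_{\sigma>3\delta}f\,d\tm$, we obtain
\begin{equation}\label{lower}
 \int\lambda\big(-\ip{V'}{\nabla f}+Ff\big)\,d\m\geq
 \int\Big(\frac A2E^2-C|K|\Big)f\,d\tm-C\eps^2\delta^{-1}I .
\end{equation}

3) \emph{Comparison with the truncated metric.}
On $\{\sigma\leq3\delta\}$ we have $\lambda=1$, $\widetilde V=V$,
$\widetilde F=F$, $\tm=\m$, and
\[
 |V'-V|\leq CA\delta\chi\big(|\nabla G|+r^{-1}\big)\leq CE .
\]
On $\{\sigma>3\delta\}$ we have $\chi=1$, and \eqref{tildeG} gives
\[
 |\widetilde V|+\lambda|V'|\leq C(E+\eps/r),\qquad
 |\widetilde F|+\lambda|F|\leq C(E^2+\eps^2/r^2).
\]
These constants do not depend on $A$ or $\delta$. We apply \eqref{lich} to
$\tG$ and compare its right side with the left side of \eqref{lower}. Using
$|df|\leq2|\psi||\tn\psi|$, we find
\[
 4\|\tD\psi\|^2\geq3\|\tn\psi\|^2+\Big(\frac A2-C\Big)\|E\psi\|^2
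 -C|K|\,\|\psi\|^2-C\eps^2\delta^{-1}I .
\]
Finally $|d\vartheta|\leq CE/\delta$, and $\vartheta|\psi|$ vanishes on at
least half of each cell. The Euclidean Poincar\'e inequality, summed over the
cells, gives
\[
 I\leq C\big(\|\tn\psi\|^2+\delta^{-2}\|E\psi\|^2\big).
\]
For $A$ large and $\eps^2$ small compared with $\delta^3$, we conclude that
$\|E\psi\|^2\leq\|\tD\psi\|^2+C|K|\,\|\psi\|^2$.
\end{proof}

\subsubsection{Regularity for a fixed scale}

\begin{lemma}\label{reg}
The operator $\tD$ maps $W^{1,2}_{loc}(dx)$ continuously to $L^2_{loc}$. If
$\psi\in L^2(W)$ and $\tD\psi\in L^2(W)$ in the weak sense, then
$\psi\in W^{1,2}_{loc}(W,dx)$.
\end{lemma}

\begin{proof}
Work in the coordinates of a cell. Put $\tau=n-\operatorname{tr}G$ and
$y=(M\delta-\tau)_+$. Since $G\leq1+\eps$, we have $y\leq C\delta$, and $G$ is
close to $1$ where $y>0$. Also $y\geq\delta$ where $\sigma\leq4\delta$. For
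smooth $f$ supported in the cell,
\[
 0\leq\Ric(f^2y^2\cdot1)\leq\int\Big(-yf^2|\nabla\tau|^2
 +y^2f\ip{\nabla\tau}{\nabla f}-f^2y^2\sum|H^a|^2+C|K|f^2y^2\Big)d\m .
\]
The first two terms add up to at most $y^3|\nabla f|^2/4$. With
\eqref{tildeG} we get
\[
 \int|\partial\tG|^2f^2\,dx\leq C\delta\int|\partial f|^2dx+C_r\int f^2dx .
\]
Interpolate smoothly between $\tG$ and $1$ outside a smaller ball. The
inequality then holds on $\RR^n$, and multiplication by $(\det\tG)^{\pm1/4}$
preserves $W^{1,2}(\RR^n)$. After conjugation by this function, $\tD$ is
symmetric on $L^2(dx)$. It differs from the flat Dirac operator by a term of
relative bound $C\sqrt\delta$. By the Kato--Rellich theorem it is self-adjoint
on $W^{1,2}(\RR^n)$. Both assertions follow.
\end{proof}

\subsection{The regular part}

\begin{proposition}\label{regular}
Every point of $X^\circ$ is good.
\end{proposition}

\begin{proof}
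We check the hypothesis of Lemma \ref{criterion} on $W$. We identify spinors
for $G$ and for $\tG$ through their components. Let $\xi\in L^2(W,\m)$. The
operator $\tD$ is symmetric on compactly supported $W^{1,2}$ spinors, and
$\tm\leq\m$. So there is a weak solution of $(\tD+i\mu)\psi_r=\xi$ on $W$ with
\[
 \|\psi_r\|_{L^2(\tm)}\leq\|\xi\|_{L^2(\m)}/|\mu| .
\]
Let $\varphi\in C_c^\infty(W)$. By Lemma \ref{reg}, $\varphi\psi_r$ is a limit
of smooth spinors in the graph norm of $\tD$. Their products with
$1-\vartheta$ are test spinors supported where $\tG=G$. By Proposition
\ref{key}, these products converge in the graph norm of $D$. Thus
$\psi_r'=(1-\vartheta)\psi_r$ satisfies $\varphi\psi_r'\in\cD$ and
\[
 (D+i\mu)(\varphi\psi_r')=(1-\vartheta)\varphi\xi+c(d\varphi)\psi_r'
 -c(d\vartheta)\varphi\psi_r .
\]
The matrices $\tG$ are bounded above uniformly in $r$. Hence Proposition
\ref{key} bounds the last term in $L^2(\m)$ uniformly in $r$. This term is
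supported in $\{\sigma>2\delta\}$. The measure of that set tends to $0$,
because $\limsup_{r\to0}\sigma\leq C\eps$ at almost every point. So the last
term tends weakly to $0$.

The graph of $D$ is weakly closed. Any weak limit $\psi$ of the $\psi_r'$
therefore lies in $\cD_{loc}(W)$, solves $(D+i\mu)\psi=\xi$, and has the
required norm.
\end{proof}

\section{Self-adjointness and duality for spin spaces}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $X$ be a spin space. Its Dirac operator is essentially self-adjoint on
test spinors and has compact resolvent. Every spinor in its domain satisfies
\[
 \|D\psi\|^2\geq\|\nabla\psi\|^2+\frac{nK}4\|\psi\|^2 .
\]
The operator defines a class $[D]\in KO_n(X)$.
\end{theorem}

\begin{proof}
It suffices to show that $X$ has no bad point. Then $D$ is self-adjoint, and
the inequality is Proposition \ref{lichprop}. Lemma \ref{compact}, applied to
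a constant sequence, shows that the resolvent is compact. Finally $D$ is real,
odd and $\mathrm{Cl}_n$-linear, and has bounded commutators with Lipschitz
functions. It is thus an unbounded Kasparov module \cite{BJ}.

Let $\mathcal B$ consist of $X$ and its blow-ups. Suppose that some member of
$\mathcal B$ has a bad point. Let $\Theta^*$ be the supremum of the densities
of all bad points of all members of $\mathcal B$. By Proposition
\ref{regular}, $0<\Theta^*\leq1-\eps_0$. We reach a contradiction in two
parts.

\medskip\noindent\textbf{First part of the proof.}
Let $Y=\RR^k\times\cC$ be a blow-up which is a cone whose vertices have
density $\Theta^*$. The points outside the spine have larger density, so they
are good. We show that $D$ is self-adjoint on $Y$ and that
\begin{equation}\label{hardy}
 \|\rho^{-1}\psi\|\leq C_0\|D\psi\|\quad\text{for }\psi\in\cD,\qquad
 C_0=\frac2{1-\Theta^*} .
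\end{equation}

Suppose $\ell=2$. Then $\cC=\cC_\beta$ with $\beta=\Theta^*$, and the spin
structure extends across the spine. The Dirac operator of the link has
eigenvalues $(j+\frac12)/\beta$, $j\in\ZZ$, which avoid $]-\frac12,\frac12[$.
By \cite{Chou} and a Fourier transform in $t$, the operator is already
essentially self-adjoint on smooth spinors compactly supported off the spine.
The spin holonomy of a circle around the spine has eigenvalues
$e^{\pm i\pi(1-\beta)}$. The Wirtinger inequality on these circles gives
\eqref{hardy}.

Suppose $\ell\geq3$. We write $y'=\ip{\nabla\rho}{\nabla y}$. In polar
coordinates, for $y\in W^{1,2}$ compactly supported off the spine,
\begin{equation}\label{null}
 \int\Big(\frac{2yy'}\rho+(\ell-2)\frac{y^2}{\rho^2}\Big)d\m=0 .
\end{equation}
Taking $y=|\psi|$ and using Proposition \ref{lichprop}, we get \eqref{hardy}.
By density, \eqref{null} then holds for $y=|\psi|$ with any $\psi\in\cD$.

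Let $D^*\eta=\pm i\eta$. We must show that $\eta=0$. The translations of
$\RR^k$ lift to a unitary group commuting with $D$. In the product charts of
\ref{charts} they act by ordinary translations, and
$\nabla_{\partial/\partial t_j}=\partial/\partial t_j$. After convolution in
$t$, we may thus assume that these derivatives of $\eta$ are in $L^2$. Off the
spine, $\eta$ is locally in $\cD$.

Complete $e_1=\nabla\rho$ to a measurable orthonormal frame
$e_1,\dots,e_\ell$ of the directions orthogonal to $\RR^k$. Then
$\xi=\sum_jc(e_j)\nabla_{e_j}\eta$ is in $L^2$, and
\[
 |\nabla_{e_1}\eta|\leq|\xi|+\sqrt{\ell-1}\,
 \Big(\sum_{j\geq2}|\nabla_{e_j}\eta|^2\Big)^{1/2}.
\]
Fix $\kappa$ with $\max(1,4/\ell)<\kappa<\ell/(\ell-1)$ and put $h=|\eta|$. We
obtain the refined Kato inequality
$|\nabla\eta|^2\geq\kappa h'^2-C|\xi|^2$.

Let $w=\min(\rho/s,1)$. It is a limit of uniformly Lipschitz functions
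compactly supported off the spine, with gradients converging almost
everywhere. So $w\eta\in\cD$. Expanding
$\|\nabla(w\eta)\|^2\leq\|D(w\eta)\|^2$ gives
\[
 \int\big(\kappa w^2h'^2+2ww'hh'\big)\leq\int(2ww'+w^2)h^2+C\|\xi\|^2 .
\]
Put $y=wh$ and add \eqref{null}. The integrand on the left becomes
\[
 \begin{cases}
 \kappa y'^2+2yy'/\rho+(\ell-2)\,y^2/\rho^2&\text{if }\rho>s,\\
 \kappa y'^2+2(2-\kappa)\,yy'/\rho+(\ell-4+\kappa)\,y^2/\rho^2&\text{if }\rho<s .
 \end{cases}
\]
These quadratic forms in $(y',y/\rho)$ have determinants $\kappa(\ell-2)-1$
and $\kappa\ell-4$, so they are positive definite. The right side is at most
$\int(2y^2/\rho+y^2)+C\|\xi\|^2$. Hence $\|y/\rho\|$ is bounded as $s\to0$,
and $\eta/\rho\in L^2$. It follows that $w\eta\to\eta$ in graph norm. Thus
$\eta\in\cD$, and $\eta=0$ since $D$ is symmetric.

We now derive weighted estimates, for any $\ell\geq2$. Let $Z$ be a nonempty
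closed subset of the spine and $d_Z\geq\rho$ the distance to it. Since $D$ is
self-adjoint, \eqref{hardy} and the Heinz inequality give
$\|d_Z^{-a}\psi\|\leq C_0^a\||D|^a\psi\|$ for $0\leq a\leq1$. By duality,
$\||D|^{-a}\xi\|\leq C_0^a\|d_Z^a\xi\|$. We use the first inequality with
$1-a$ and the second with $\xi=D\psi$. For compactly supported $\psi\in\cD$,
this gives
\begin{equation}\label{weight}
 \|d_Z^{a-1}\psi\|\leq C_0\|d_Z^aD\psi\|,\qquad0\leq a\leq1 .
\end{equation}

\medskip\noindent\textbf{Second part of the proof.}
On a member of $\mathcal B$, let $Z$ denote the set of bad points. For
$z\in Z$ put $T_L(z,r)=B_{Lr}(z)\cap\{d_Z\geq r\}$. We claim that for every
$L$ there are a member of $\mathcal B$, a bad point $x$ in it and $s>0$ such
that
\begin{equation}\label{piece}
 \|d_Z^{a-1}\psi\|\leq2C_0\|d_Z^aD\psi\|
\end{equation}
whenever $0\leq a\leq1$, $z\in Z\cap B_s(x)$, $r\leq s$, and $\psi\in\cD$ is
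supported in $T_L(z,r)$.

Suppose not. Take bad points $x_i\in Y_i\in\mathcal B$ with
$\Theta(x_i)\to\Theta^*$. Take $s_i\leq i^{-2}$ such that the volume ratio of
$B_{is_i}(x_i)$ tends to $\Theta^*$. Let $a_i,z_i,r_i,\psi_i$ violate
\eqref{piece} for $x_i$ and $s_i$. A subsequence of $(Y_i,r_i^{-1}d,z_i)$
converges to a blow-up $Y$. We may assume that the bad sets converge to a
closed set $Z_\infty$ containing the base point, and that $a_i\to a$.

The volume ratio of $B_{is_i}(z_i)$ also tends to $\Theta^*$. By
Bishop--Gromov, the volume ratio of $Y$ at infinity is at least $\Theta^*$.
Bad points have density at most $\Theta^*$, so every ball centered on
$Z_\infty$ has ratio at most $\Theta^*$. Hence all these ratios equal
$\Theta^*$. Thus $Y$ is a cone as in the first part, and $Z_\infty$ lies in
its spine.

After rescaling, normalize $\|d_Z^{a_i-1}\psi_i\|=1$. The $\psi_i$ are bounded
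in graph norm. By Lemma \ref{compact} they subconverge strongly to a compactly
supported $\psi\in\dom D^*=\cD(Y)$. It satisfies
$\|d_{Z_\infty}^{a-1}\psi\|=1$ and $2C_0\|d_{Z_\infty}^aD\psi\|\leq1$. This
contradicts \eqref{weight} and proves the claim.

Next we patch the estimates \eqref{piece}. Let $N$ be large. Take a Lipschitz
function $\alpha$ supported in $[-1,1]$ with $\sum_k\alpha(\cdot-k)^2=1$.
Multiply each $\alpha(N^{-1}\log d_Z-k)$ by a quadratic partition of unity
subordinate to balls of radius $Ne^{N(k+1)}$ with bounded overlap. Where $d_Z$
is small and positive, we obtain functions $f_j$ with
\[
 \sum f_j^2=1,\qquad\sum|\nabla f_j|^2\leq C(Nd_Z)^{-2},
\]
where $C$ depends only on $n$. Each $f_j$ is supported in a set $T_L(z,r)$
with $L=4Ne^{2N}$. Take $x$ as in the claim for this $L$. We apply
\eqref{piece} to the $f_j\psi$, sum the squares, and absorb the gradient terms
by choosing $N$ large. This gives a bounded neighborhood $W$ of $x$ such that
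\begin{equation}\label{global}
 \|d_Z^{a-1}\psi\|\leq4C_0\|d_Z^aD\psi\|,\qquad0\leq a\leq1,
\end{equation}
for all $\psi\in\cD$ compactly supported in $W\setminus Z$.

Let $\eta\in\dom D^*$ have compact support in $W$. Suppose that
$d_Z^{a-1}\eta\in L^2$ for some $a\in\,]0,1]$. This is true for $a=1$. Put
$\gamma=\min(a,1/8C_0)$ and $w=\min(d_Z^{-\gamma},\Lambda)$, so that
$|\nabla w|\leq\gamma w/d_Z$. Put $\theta_j=\min(1,(jd_Z-1)_+)$. The support
of $\theta_jw\eta$ consists of good points, so \eqref{global} applies to it.
After absorbing the term in $\nabla w$, we get
\[
 \|d_Z^{a-1}\theta_jw\eta\|\leq8C_0\Big(\|d_Z^{a-\gamma}D^*\eta\|
 +2\Lambda\,\|1_{d_Z\leq2/j}\,d_Z^{a-1}\eta\|\Big).
\]
The set $Z$ is negligible, since it misses the regular part. Letting
$j\to\infty$ and then $\Lambda\to\infty$, we find
$d_Z^{a-\gamma-1}\eta\in L^2$. After finitely many steps, $\eta/d_Z\in L^2$.
Then $\theta_j\eta\to\eta$ in graph norm, so $\eta\in\cD$. Thus $x$ is good,
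which is the desired contradiction.
\end{proof}

\subsection{Stability}

\begin{theorem}\label{stable}
Let $X_i$ be spin spaces with the same $K$, bounded diameters and volumes
bounded below. A subsequence converges, and its limit $X$ is a spin space.
Along this subsequence the eigenvalues of the Dirac operators converge with
multiplicities. If $f_i$ are uniformly Lipschitz maps from $X_i$ to a finite
polyhedron $P$ which converge to $f$, then $f_{i*}[D_{X_i}]=f_*[D_X]$ in
$KO_n(P)$ for large $i$.
\end{theorem}

\begin{proof}
A limit exists by \ref{blowup}. Suppose that it has a blow-up
$Y=\RR^{n-2}\times\cC_\beta$ whose spin structure does not extend across the
spine. On spinors $\rho^{-1/2}\eta_0(t,\rho)$, written in the polar frame, $D$
acts as the flat Dirac operator of the half-space $\{\rho>0\}\subset\RR^{n-1}$.
A fundamental solution with its pole outside this half-space gives a nonzero
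$\eta\in L^2$ with $D^*\eta=i\eta$ and $\int_{\rho<s}|\eta|^2=O(s)$.

The cone $Y$ is a limit of rescalings of the $X_i$, whose Dirac operators are
self-adjoint. By Lemma \ref{compact} there is $\psi$ with $(D^*+i)\psi=\eta$
and $|\psi|\in W^{1,2}(Y)$. The Sobolev inequality on $\cC_\beta$ gives
$\int_{\rho<s}|\psi|^2=O(s^{3/2})$. With $\theta_s=\min(1,(\rho/s-1)_+)$,
\[
 \ip\eta{\theta_s\eta}=\ip\psi{c(d\theta_s)\eta}=O(s^{1/4}).
\]
This forces $\eta=0$, a contradiction. So $X$ is a spin space.

The strongly convergent sequences of spinors form a Hilbert module
$\mathcal E$ over $C(\NN\cup\{\infty\})$. By Lemma \ref{compact} and the
self-adjointness of $D_X$, the resolvents $(D_{X_i}+i\mu)^{-1}$ and their
adjoints send weakly convergent sequences to strongly convergent ones. They
therefore define compact operators on $\mathcal E$. This gives the convergence
of the eigenvalues.

The Lipschitz functions on $P$ have uniformly bounded commutators with the
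$D_{X_i}$. As in \cite{BJ}, we get a Kasparov module for $C(P)$ over
$C(\NN\cup\{\infty\})$. Since $P$ is finite, $KKO(C(P),\cdot)$ commutes with
inductive limits. The classes of the fibers are thus constant near $\infty$.
\end{proof}

Let $\alpha(X)\in KO_n(\mathrm{pt})$ be the Clifford index of $D$. For a spin
manifold this is the usual $\alpha$-invariant.

\begin{corollary}
Let $X$ be a spin space.
\begin{enumerate}
\item Every eigenvalue $\nu$ of $D$ satisfies $\nu^2\geq n^2K/4(n-1)$. In
particular $\alpha(X)=0$ if $K>0$.
\item If $K=0$ and $\alpha(X)\neq0$, then $X$ has a nonzero parallel spinor.
\item Closed spin manifolds with $\alpha\neq0$ and a common lower Ricci bound
cannot converge without collapse to a space which is $\mathrm{RCD}(K',n)$ for
some $K'>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first two points follow from Theorem \ref{main} and
$|D\psi|^2\leq n|\nabla\psi|^2$. The third follows from the first and Theorem
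\ref{stable}, since $D$ does not depend on the choice of $K$.
\end{proof}

\subsection{Duality on the regular part}

\begin{theorem}\label{dual}
Let $X$ be a spin space. The restriction of $[D]$ to $X^\circ$ is a
$KO$-orientation. The cap product with it is an isomorphism
$KO^j_c(X^\circ)\to KO_{n-j}(X^\circ)$.
\end{theorem}

\begin{proof}
Let $\Theta(x)=1$. The rescalings of $X$ at $x$ converge to $\RR^n$, and the
normalized coordinates $v_i$ subconverge to an isometry. Let $B$ be the open
unit ball of $\RR^n$, and let $C_0(B)$ act through the $v_i$. By Lemma
\ref{compact}, the products of the resolvents with elements of $C_0(B)$ are
compact on $\mathcal E$. As in the previous proof, we get a Kasparov module
over $C(\NN\cup\{\infty\})$. Its fiber at $\infty$ is the Euclidean Dirac
class, which generates $KKO_n(C_0(B),\RR)=\ZZ$.

So $[D]$ restricts to a generator on a small coordinate ball around $x$. Such
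points are dense in the manifold $X^\circ$, and the local degree of a class is
locally constant. Hence $[D]$ is an orientation. The isomorphism follows by
the Mayer--Vietoris argument.
\end{proof}

\begin{remark}
Suppose that $X$ is also homeomorphic to a stratified pseudomanifold. The
duality of \cite{DL} then identifies the complexification of $[D]$ with a
unique element of $K_n(C^*(T^{\mathsf S}X))$. This element is a noncommutative
symbol for $D$, although the metric need not be conical along the strata, nor
smooth on any open set.
\end{remark}

\end{document}
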